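\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\epsilon}
\newcommand{\tx}{\tilde{x}}
\DeclareMathOperator*{\argmin}{arg\,min}
\DeclareMathOperator{\osc}{osc}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}

\title{The Limit Distribution of the Fixed Effects Estimator\\ in Quantile Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Quantile regression with fixed effects is a standard method for panels with $N$ units and $T$ periods. Its limit distribution is known when there are only unit effects and $N$ is much smaller than $T$. When $N$ and $T$ are comparable, or when period effects are added, the available theory needs a smooth loss. We find the limit distribution of the unsmoothed estimator in both situations, for independent errors that need not be identically distributed or have any moments.

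With unit and period effects and $N\asymp T$, the slope estimator is $\sqrt{NT}$-consistent and asymptotically normal around an explicit bias. We also obtain a uniform expansion of all the fitted effects, and valid bias corrected confidence sets. With unit effects only, the limit law holds for $N$ almost as large as $T^2$.

The proof starts from the submodular structure that Ghoshal and Chatterjee used to characterize quantile total variation denoising. This structure gives pointwise control of the fit and singles out a greatest solution. We describe that solution exactly by a spanning tree, and use the description to compute its distribution.
\end{abstract}

\section{Introduction}

\subsection{Quantile Regression with Two-Way Fixed Effects}

We study the panel model
\begin{equation}\label{eq:model}
y_{it}=x_{it}^\top\beta^*+\alpha_i^*+\gamma_t^*+\eps_{it},\qquad i\in[N],\ t\in[T],
\end{equation}
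in which each error has $\tau$-th quantile zero. The fixed effects estimator is any element
\begin{equation}\label{eq:est}
(\hat\beta,\hat\alpha,\hat\gamma)\in\argmin_{\beta,\alpha,\gamma}\ \sum_{i,t}\rho_\tau(y_{it}-x_{it}^\top\beta-\alpha_i-\gamma_t),
\end{equation}
where $\rho_\tau(x)=\max\{\tau x,(\tau-1)x\}$ is the check loss of Koenker and Bassett \cite{KB}. The one-way version, which omits $\gamma$, is due to Koenker \cite{K04}.

For smooth losses, the effect of estimating so many nuisance parameters is well understood. When $N/T$ has a positive limit, the slope estimator is asymptotically normal, with a bias of the same order as its standard deviation. See Hahn and Newey \cite{HN} for one-way models and Fern\'andez-Val and Weidner \cite{FW} for two-way models. These results rest on higher order Taylor expansions of the loss.

Less is known for the check loss. In the one-way model, Kato, Galvao and Montes-Rojas \cite{KGM} proved asymptotic normality when $N^2(\log N)^3/T\to0$. Galvao, Gu and Volgushev \cite{GGV} weakened this to $N/T\to0$, up to logarithmic factors. Galvao and Kato \cite{GK} reached the regime $N\asymp T$ for a different estimator, defined by a kernel smoothed loss. Smoothing is also used for the limit theory of quantile factor models in \cite{CDG}, and two-way quantile effects are estimated through distribution regression in \cite{CFW}.

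This leaves open whether \eqref{eq:est} itself has a limit law when $N\asymp T$. In the two-way model the difficulty cannot be avoided by taking $T$ large. The squared number of parameters, about $(N+T)^2$, always exceeds the sample size, so results for M-estimators of growing dimension such as \cite{HS} do not give a limit law. We know of no earlier limit theorem for $\hat\beta$ in the two-way model.

We settle the question for independent errors. Regard the rows $i$ and the columns $t$ as the vertices of a complete bipartite graph with vertex set $V$. Its edges are the cells $e=(i,t)$. A matrix of the form $(\alpha_i+\gamma_t)$ is called \emph{additive}. Put
\[
n=\sqrt{NT},\qquad v=\tau(1-\tau),\qquad \psi_e=\tau-\one\{\eps_e<0\}.
\]

\begin{definition}\label{def:main}
Let $F_e$ be the distribution function of $\eps_e$, and let $f_e=F_e'(0)$ and $f_e'=F_e''(0)$. For a vertex $k$ put $d_k=\sum_{e\ni k}f_e$. Let $\tx$ be the residual of the $f$-weighted least squares fit of each coordinate of $x$ by an additive matrix, so that
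\begin{equation}\label{eq:orth}
\sum_{e\ni k}f_e\tx_e=0\qquad\text{for all }k\in V.
\end{equation}
Define
\[
H=\frac1{n^2}\sum_ef_e\tx_e\tx_e^\top,\qquad G=\frac1{n^2}\sum_e\tx_e\tx_e^\top,\qquad \Sigma=vH^{-1}GH^{-1},\qquad \xi=\frac1n\sum_e\tx_e\psi_e,
\]
\[
b=-\frac{v}{2n}\sum_{i,t}\tx_{it}f_{it}'\Big(\frac{T}{d_i^2}+\frac{N}{d_t^2}\Big),\qquad
\alpha_i^\circ=\frac1{d_i}\sum_t\psi_{it},\qquad \gamma_t^\circ=\frac1{d_t}\sum_i\psi_{it}.
\]
\end{definition}

\begin{assumption}\label{ass}
The level $\tau\in(0,1)$, the dimension $p$ and the constants $c_0,C_0>0$ are fixed.
\begin{enumerate}
\item[(a)] The regressors $x_e\in\R^p$ are nonrandom and $\|x_e\|\le C_0$.
\item[(b)] The errors are independent, each $F_e$ is continuous, and $F_e(0)=\tau$. On $[-c_0,c_0]$, each $F_e$ has three derivatives bounded by $C_0$, and $f_e\ge c_0$.
\item[(c)] The smallest eigenvalue of $H$ is at least $c_0$.
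\end{enumerate}
\end{assumption}

All arrays may change with $(N,T)$, and the effects $\alpha^*,\gamma^*$ are unrestricted. Strictly exogenous random regressors are covered by conditioning on them. Our main result is the following.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold, and let $N,T\to\infty$ with $N/T$ bounded away from $0$ and $\infty$. For every measurable choice of minimizer in \eqref{eq:est}, the following hold.
\begin{enumerate}
\item[(1)] (Limit Law of the Slope) We have
\begin{equation}\label{eq:main}
\sqrt{NT}\,(\hat\beta-\beta^*)=H^{-1}(\xi+b)+o_P(1).
\end{equation}
In particular, $\Sigma^{-1/2}\{\sqrt{NT}(\hat\beta-\beta^*)-H^{-1}b\}$ converges in law to $\mathcal N(0,I_p)$.
\item[(2)] (Pointwise Expansion of the Effects) For a constant $C$, with probability tending to one,
\[
\max_{i,t}\big|(\hat\alpha_i+\hat\gamma_t)-(\alpha_i^*+\gamma_t^*)-(\alpha_i^\circ+\gamma_t^\circ)\big|\le Cn^{-3/4}(\log n)^3.
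\]
\item[(3)] (Valid Inference) With the estimates of Definition~\ref{def:plug} and $\tilde\beta=\hat\beta-\hat H^{-1}\hat b/n$, the vector $\hat\Sigma^{-1/2}\sqrt{NT}(\tilde\beta-\beta^*)$ converges in law to $\mathcal N(0,I_p)$.
\end{enumerate}
\end{theorem}

\begin{definition}\label{def:plug}
Let $\mathsf K$ be a $C^2$ probability density on $\R$ supported in $[-1,1]$, let $\nu=n^{-1/8}$, and let $\hat\eps_e$ be the residuals of \eqref{eq:est}. Put $\hat f_e=\mathsf K(\hat\eps_e/\nu)/\nu$ and $\hat f_e'=-\mathsf K'(\hat\eps_e/\nu)/\nu^2$. Using these in place of $f_e,f_e'$ in Definition~\ref{def:main} turns $d,\tx,H,G,\Sigma,b$ into $\hat d,\hat x,\hat H,\hat G,\hat\Sigma,\hat b$.
\end{definition}

The vector $b$ is bounded, and its two terms come from estimating the unit effects and the period effects. By \eqref{eq:orth}, it vanishes if $f_e'/f_e$ is the same for all cells, as for identically distributed errors. It does not vanish in general. For example, take $N,T$ even and $x_{it}=(-1)^{i+t}$. Let $\eps_{it}$ have a smooth density $g$ where $x_{it}=1$ and density $2g(2\,\cdot)$ elsewhere. Then
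\[
H^{-1}b=\frac{v\,g'(0)}{9g(0)^3}\Big(\sqrt{N/T}+\sqrt{T/N}\Big).
\]
So uncorrected confidence intervals have the wrong asymptotic coverage whenever $g'(0)\ne0$.

\subsection{Submodularity and an Exact Description of the Fit}

Our starting point is the work of Ghoshal and Chatterjee \cite{GC} on quantile total variation denoising, extended to graphs in \cite{CG}. They sum the subgradient equations over a set on which the fit is high, which turns optimality into an inequality between counts of observations. Submodularity then provides a greatest solution, and they identify it exactly by raising it slightly on a set.

After a change of sign in $\gamma$, the criterion in \eqref{eq:est} is submodular in the effects, so these arguments have counterparts here. The first gives part (2) of Theorem~\ref{thm:main}. The second shows that the greatest solution interpolates the data on a spanning tree, and that each tree is compatible with at most one vector of row and column counts of negative residuals.

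This exact description is what we need for part (1). The $N+T-1$ interpolated cells could by themselves move the score for $\beta$ as much as the bias does. An expansion of the effects such as part (2) does not say where these cells are. We instead write down the joint law of the tree, the effects and the residual signs, and bound it by a simple reference law times $e^{o(n)}$. Events of reference probability $e^{-cn}$ can then be ignored.

Several tools come from elsewhere. The link between least absolute deviation fits of tables and transportation problems is classical \cite{Kem}, and our trees are the strongly feasible bases of the network simplex method \cite{Cun}. Summing over bases to get the density of a regression quantile goes back to \cite{KB}; Portnoy \cite{Por} combined it with a local limit theorem in fixed dimension. Tilting and Fourier estimates for the margins of binary tables appear in \cite{CM,BH}, and branching approximations to random spanning trees in \cite{Gri,HNT}. The iteration over level sets in Step 1 below is of De Giorgi type.

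\subsection{The One-Way Model}

With unit effects only, the rows decouple at fixed $\beta$ and each fitted effect is an order statistic. A direct argument then gives the analogue of \eqref{eq:main} whenever $N(\log T)^8/T^2\to0$; see Theorem~\ref{thm:one}. This range includes $N\asymp T$, as well as panels in which the bias dominates the standard deviation. The bias has the form found in \cite{GK} for the smoothed estimator with independent data.

\subsection{Outline of the Paper}

Section~\ref{sec:proof} proves Theorem~\ref{thm:main}, Section~\ref{sec:one} treats the one-way model, and Section~\ref{sec:sum} summarizes. Four auxiliary lemmas are proved in Appendix A.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Proof Outline}

Convexity reduces part (1) to an expansion of the profile score at a fixed slope. We obtain the expansion in four steps.
\begin{enumerate}
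\item A cut identity on level sets shows that every solution is uniformly close to $(\alpha^\circ,\gamma^\circ)$.
\item The greatest solution is characterized by a spanning tree and the margins of its sign matrix.
\item Its law is compared with one in which the vertices choose their parents independently.
\item This comparison controls the interpolated cells and the cells whose sign is changed by the fit.
\end{enumerate}
Parts (2) and (3) then follow from part (1) and Step 1.

Constants $c,C$ may change from line to line, and inequalities are asserted for all large $n$. We write $\osc$ for the maximum minus the minimum, and set
\[
\ell=\log n,\qquad \delta=n^{-1/2}\ell,\qquad \kappa=n^{1/4}\ell,\qquad \eta=n^{-3/4}\ell^2 .
\]

\subsection{Proof of Part (1)}

First, $\tx$ is bounded. Write one coordinate as $x_{it}=\tx_{it}+A_i+B_t$. By \eqref{eq:orth}, $A_i$ is an average of the numbers $x_{it}-B_t$ with weights at least $c/T$. Hence $\osc A\le2C_0+(1-c)\osc B$, and the same holds with $A$ and $B$ exchanged. Both oscillations are therefore bounded, and $|A_i+B_t|\le C_0+\osc B$.

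For $u\in\R^V$ put $\Delta(u)_{it}=u_i-u_t$, so that $u$ stands for $(\alpha,-\gamma)$. For a matrix $z$ define
\[
L_z(u)=\sum_e\rho_\tau(z_e-\Delta(u)_e),\qquad M(z)=\min_uL_z(u).
\]
Call a matrix $a$ a \emph{certificate} for $u$ if its entries lie in $[\tau-1,\tau]$, its row and column sums vanish, $a_e=\tau$ where $z_e>\Delta(u)_e$, and $a_e=\tau-1$ where $z_e<\Delta(u)_e$. By the subgradient condition, $u$ minimizes $L_z$ if and only if it has a certificate.

A certificate is orthogonal to all additive matrices. This has three consequences. For every $S\subseteq V$ we have the \emph{cut identity}
\begin{equation}\label{eq:cut}
\sum_e\sigma_e^Sa_e=0,\qquad\text{where }\sigma^S_{it}=\one\{i\in S\}-\one\{t\in S\}.
\end{equation}
For every $u'$ we have
\begin{equation}\label{eq:gap}
L_z(u')-L_z(u)=\sum_e\big\{\rho_\tau(z_e-\Delta(u')_e)-a_e(z_e-\Delta(u')_e)\big\},
\end{equation}
with all terms nonnegative. Finally, $M(z)=\langle a,z\rangle$ and $M(z')\ge\langle a,z'\rangle$ for all $z'$, so $a$ is a subgradient of $M$ at $z$.

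Adding an additive matrix to $z$ does not change $M$. Thus $n(\hat\beta-\beta^*)$ minimizes the convex function $m(h)=M(z^h)$, where $z_e^h=\eps_e-\tx_e^\top h/n$. If $a$ is a certificate for the data $z^h$ and $U(h)=n^{-1}\sum_e\tx_ea_e$, then $-U(h)$ is a subgradient of $m$ at $h$. We will prove, for each fixed $h$ and a suitable certificate, that
\begin{equation}\label{eq:score}
U(h)=\xi+b-Hh+o_P(1).
\end{equation}

This implies part (1). By convexity, for every integer $J\ge1$,
\[
-\frac1J\sum_{j=0}^{J-1}h^\top U(jh/J)\le m(h)-m(0)\le-\frac1J\sum_{j=1}^{J}h^\top U(jh/J).
\]
Since $J$ is arbitrary, $m(h)-m(0)=\frac12h^\top Hh-h^\top(\xi+b)+o_P(1)$. We now use the Basic Corollary of \cite{HP}: if random convex functions equal $\frac12h^\top H_\infty h-h^\top Z_n+o_P(1)$ at each fixed $h$, with $H_\infty$ positive definite and $Z_n=O_P(1)$, then their minimizers equal $H_\infty^{-1}Z_n+o_P(1)$. Applying it along subsequences on which $H$ converges gives \eqref{eq:main}. The normal limit follows from the Lindeberg theorem, because $\xi$ is a sum of independent centered terms of size $O(1/n)$ with covariance $vG\succeq cI_p$.

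\begin{proof}[\underline{Step 1: A pointwise bound}]
Let $u^\circ=(\alpha^\circ,-\gamma^\circ)$ and $\Delta^\circ=\Delta(u^\circ)$, and define
\[
D_e(\omega)=\one\{\eps_e<\Delta_e^\circ+\omega\}-\one\{\eps_e<0\}-f_e(\Delta_e^\circ+\omega).
\]

\begin{lemma}\label{lem:counts}
With probability tending to one, the following hold.
\begin{enumerate}
\item[(a)] All $|\alpha_i^\circ|$ and $|\gamma_t^\circ|$ are at most $\delta/8$. All of $|\sum_tf_{it}\gamma_t^\circ|$, $|\sum_if_{it}\alpha_i^\circ|$ and $|\sum_t\gamma_t^\circ|$ are at most $\ell$.
\item[(b)] For all $|\omega|\le\delta/8$, every row and column sum of $D(\omega)$ is at most $C\kappa$ in absolute value, and $|\sum_{e\in I\times J}D_e(\omega)|\le C\kappa(|I|+|J|)$ for all $I\subseteq[N]$ and $J\subseteq[T]$.
\item[(c)] Every row and column has at most $C_1n\delta$ cells with $|\eps_e|\le\delta$, where $C_1$ is a constant.
\end{enumerate}
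\end{lemma}

\begin{proposition}\label{prop:point}
On the event of Lemma~\ref{lem:counts}, for every $z$ with $\max_e|z_e-\eps_e|\le\ell/n$, every minimizer $u$ of $L_z$ satisfies $\osc(u-u^\circ)\le C\eta\ell$.
\end{proposition}

To prove this, let $a$ be a certificate for $u$, and put $g=u-u^\circ$ and $\Delta=\Delta(u)$. Fix a level $r$, and let $S=\{g>r\}$, $S'=\{g>r+\eta\}$ and $\sigma=\sigma^S$. For a cell with $\sigma_e\ne0$, let $\iota_e=1$ if $e$ has an endpoint in $S'$ and $\iota_e=0$ otherwise. Then $\sigma_e(\Delta_e-\Delta_e^\circ)>\eta\iota_e$. Put $\omega_e=\sigma_e(\eta\iota_e-\ell/n)$.

If $\sigma_e=1$ and $\eps_e<\Delta_e^\circ+\omega_e$, then $z_e<\Delta_e$ and $a_e=\tau-1$. If $\sigma_e=-1$ and $\eps_e\ge\Delta_e^\circ+\omega_e$, then $z_e>\Delta_e$ and $a_e=\tau$. So in all cases
\[
\sigma_ea_e\le\sigma_e\big(\tau-\one\{\eps_e<\Delta_e^\circ+\omega_e\}\big)
=\sigma_e(\psi_e-f_e\Delta_e^\circ)-\sigma_eD_e(\omega_e)-f_e(\eta\iota_e-\ell/n).
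\]
Sum over the at most $Cn|S|$ cells with $\sigma_e\neq0$. The left side sums to zero by \eqref{eq:cut}. By Lemma~\ref{lem:counts}(a), the row and column sums of $(\psi_e-f_e\Delta_e^\circ)$ are at most $\ell$ in absolute value, so the first term on the right sums to at most $\ell|S|$.

The cells in the sum form four rectangles on which $\omega_e$ is constant. Each is a union of full rows or of full columns indexed in $S$, minus a rectangle with both index sets in $S$. By Lemma~\ref{lem:counts}(b), the second term sums to at most $C\kappa|S|$. We conclude that
\begin{equation}\label{eq:level}
\eta\cdot\#\{\text{cells joining }S'\text{ to }V\setminus S\}\le C\kappa|S|.
\end{equation}
Reversing the inequalities gives the same bound for $S=\{g<r\}$ and $S'=\{g<r-\eta\}$.

Let $r_-\le r_+$ be a median of $g$ over the rows and a median over the columns, in increasing order. If $r_+>r_-+\eta$, then \eqref{eq:level} at $r=r_-$ gives $\eta n^2/4\le C\kappa n$. This is impossible because $n\eta=\kappa\ell$. Hence $r_+-r_-\le\eta$.

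For $r\ge r_+$, the set $V\setminus S$ contains at least half of the rows and half of the columns. Then \eqref{eq:level} gives $|S'|\le C|S|/\ell\le|S|/2$. After $C\ell$ such steps the level set is empty, so $\max g\le r_++C\eta\ell$. In the same way $\min g\ge r_--C\eta\ell$.
\end{proof}

\begin{proof}[\underline{Step 2: The greatest solution}]
Call $z$ \emph{generic} if its alternating sum around every cycle is nonzero. The matrix $z^h$ is almost surely generic. Let the last column be the root $o$. For a spanning tree $\cT$ and a vertex $k\neq o$, let $e(k)$ be the edge from $k$ to its parent, and let $S_k$ consist of $k$ and its descendants. For $S\subseteq V$ let $\{S\}\in[0,1)$ be the fractional part of $\tau\sum_e\sigma^S_e$, and define
\[
\varphi(k,S)=\begin{cases}\tau-\{S\}&\text{if $k$ is a row},\\ \tau-1+\{S\}&\text{if $k$ is a column}.\end{cases}
\]
Let $u^\cT$ be the vector with $u_o^\cT=0$ and $\Delta(u^\cT)=z$ on $\cT$. For $e\notin\cT$ put $s_e^\cT=\one\{z_e<\Delta(u^\cT)_e\}$. Finally, define
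\[
a^\cT_{e(k)}=\varphi(k,S_k)\quad(k\ne o),\qquad a_e^\cT=\tau-s_e^\cT\quad(e\notin\cT).
\]

\begin{proposition}\label{prop:tree}
Let $z$ be generic. The minimizers of $L_z$ with $u_o=0$ have a coordinatewise greatest element $u^+$, and $u^+=u^\cT$ for exactly one spanning tree $\cT$. A tree has this property if and only if all row and column sums of $a^\cT$ vanish. In that case $a^\cT$ is a certificate for $u^+$.
\end{proposition}

A convex function of $u_i-u_t$ is submodular (see \cite{GC}), so $L_z(u\vee u')+L_z(u\wedge u')\le L_z(u)+L_z(u')$. The minimizers with $u_o=0$ thus form a nonempty compact set closed under $\vee$. Its element with the largest coordinate sum is the greatest one, $u^+$. Let $a$ be a certificate for $u^+$.

Consider the graph of cells with zero residual. Suppose it has a component $S$ not containing $o$. For small $\zeta>0$, every term of \eqref{eq:gap} vanishes at $u'=u^++\zeta\one_S$, which contradicts maximality. So the graph is connected. It has no cycle because $z$ is generic. It is therefore a spanning tree $\cT$, and the only one with $u^+=u^\cT$.

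Next take $u'=u^++\zeta\one_{S_k}$. For small $\zeta$, only the term $e(k)$ of \eqref{eq:gap} can be nonzero, and maximality forces it to be positive. Hence $a_{e(k)}\in(\tau-1,\tau]$ if $k$ is a row, and $a_{e(k)}\in[\tau-1,\tau)$ if $k$ is a column. Every other cell crossing the cut $S_k$ lies off the tree and has $a_e\equiv\tau\pmod 1$. So \eqref{eq:cut} gives
\[
\sigma^{S_k}_{e(k)}(a_{e(k)}-\tau)\equiv-\tau\sum_e\sigma_e^{S_k}\pmod1 .
\]
A half-open interval of length one contains a single solution of this congruence, and it is $\varphi(k,S_k)$. Thus $a=a^\cT$.

Conversely, suppose the row and column sums of $a^\cT$ vanish. Then $a^\cT$ is a certificate for $u^\cT$. If $u'$ is any minimizer with $u'_o=0$, every term of \eqref{eq:gap} is zero. By the half-open ranges of $\varphi$, the term $e(k)$ is zero only if $u'-u^\cT$ is no larger at $k$ than at its parent. Hence $u'\le u^\cT$, and $u^\cT=u^+$.
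\end{proof}

\begin{proof}[\underline{Step 3: The law of the greatest solution}]
Fix $h$ and take $z=z^h$. Let $\cT$ be the tree of $u^+$, let $s=s^\cT$, and write $\Delta=\Delta(u^+)=(\alpha_i+\gamma_t)$ with $\sum_t\gamma_t=0$. By Proposition~\ref{prop:point} and the bound on $\sum_t\gamma_t^\circ$, with probability tending to one,
\begin{equation}\label{eq:close}
\max_i|\alpha_i-\alpha_i^\circ|+\max_t|\gamma_t-\gamma_t^\circ|\le C\eta\ell .
\end{equation}
Let $\cD$ be the set of additive matrices which, in this parametrization, satisfy
\[
|\alpha_i|,\ |\gamma_t|\le\delta/4,\qquad \Big|\sum_tf_{it}\gamma_t\Big|,\ \Big|\sum_if_{it}\alpha_i\Big|\le n^{1/4}\ell^4\qquad\text{for all }i,t.
\]
Let $\cG$ be the event that $\Delta\in\cD$ and all degrees in $\cT$ are at most $C_1n\delta$. If $\Delta\in\cD$, the cells of $\cT$ have $|\eps_e|\le\delta$. So \eqref{eq:close} and Lemma~\ref{lem:counts} give $\bP(\cG)\to1$.

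For $\Delta\in\cD$ define
\[
\theta_e=\Delta_e+\frac{\tx_e^\top h}{n},\qquad p_e=F_e(\theta_e),\qquad w_e=\frac{(p_e-\tau)_+}{p_e}+\frac{(\tau-p_e)_+}{1-p_e},
\]
\[
A_i=\frac{d_i\alpha_i}{T},\qquad B_t=\frac{d_t\gamma_t}{N},\qquad \chi_{it}=-\frac{A_i+B_t}{v},\qquad q_e=\frac{p_e\exp(\chi_e)}{1-p_e+p_e\exp(\chi_e)}.
\]
All of $\theta_e$, $w_e$, $\chi_e$, $p_e-\tau$ and $q_e-\tau$ are $O(\delta)$. Put
\[
X=\sum_{e\notin\cT}\tx_ew_e(s_e-q_e),\qquad \pi(\cT)=\prod_{k\ne o}\frac{f_{e(k)}}{d_k}.
\]
Consider the \emph{reference model} in which each vertex $k\ne o$ independently picks an edge $e(k)\ni k$, and hence a parent, choosing $e$ with probability $f_e/d_k$. Then $\pi(\cT)$ is the probability that these choices form $\cT$. In particular $\sum_\cT\pi(\cT)\le1$.

\begin{proposition}\label{prop:dom}
For every measurable $\Phi\ge0$ and every $\lambda\in\R^p$ with $\|\lambda\|\le1$,
\[
\E\big[\Phi(\cT,\Delta)\exp(\lambda^\top X)\one_\cG\big]\le\exp\big(n^{4/5}+C\|\lambda\|^2n\ell^2\big)\,\sup_{\Delta\in\cD}\sum_\cT\pi(\cT)\Phi(\cT,\Delta).
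\]
\end{proposition}

The proof uses the following bound on point probabilities.

\begin{lemma}\label{lem:local}
Let $\cT$ be a spanning tree with degrees at most $C_1n\delta$. Let $s_e$, $e\notin\cT$, be independent Bernoulli variables with means $\tau+O(\delta)$. Then any given vector of row and column sums of $s$ has probability at most $\exp(Cn\delta)(2\pi vT)^{-N/2}(2\pi vN)^{-T/2}$.
\end{lemma}

Fix a tree $\cT$, and let $\cM_\cT$ be the event that the row and column sums of $a^\cT$ vanish. This event prescribes the row and column sums of $s^\cT$. The errors on $\cT$ determine $\Delta(u^\cT)$ through the equations $\eps_e=\theta_e$. Given them, the $s_e^\cT$ are independent Bernoulli variables with means $p_e$. Write $\E_p$ and $\bP_p$ for this product law.

The map from $(u_k)_{k\ne o}$ to $(\Delta(u)_e)_{e\in\cT}$ is triangular with diagonal entries $\pm1$. Passing to the coordinates $(\alpha,\gamma_1,\dots,\gamma_{T-1})$ contributes a Jacobian $T$. By Proposition~\ref{prop:tree}, the expectation to be bounded equals
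\begin{equation}\label{eq:density}
T\sum_\cT\int_\cD\Phi(\cT,\Delta)\prod_{e\in\cT}F_e'(\theta_e)\ \E_p\big[\exp(\lambda^\top X)\one_{\cM_\cT}\big]\,d\alpha\,d\gamma_1\cdots d\gamma_{T-1},
\end{equation}
where the sum runs over trees with degrees at most $C_1n\delta$.

We change the means from $p$ to $q$. On $\cM_\cT$ the matrix $a^\cT$ is orthogonal to the additive matrix $\chi$, so $\sum_{e\notin\cT}\chi_e(s_e-\tau)=\sum_{e\in\cT}\chi_ea_e^\cT=O(n\delta)$. Also $p_e-\tau=f_e\Delta_e+O(\delta^2)$. Therefore, on $\cM_\cT$,
\begin{align*}
\log\frac{\bP_p(s)}{\bP_q(s)}&=\sum_{e\notin\cT}\big\{\log(1-p_e+p_e\exp\chi_e)-\chi_es_e\big\}
=\sum_e\Big(\chi_ef_e\Delta_e+\frac v2\chi_e^2\Big)+O(n^2\delta^3)\\
&=-\sum_i\frac{d_i^2\alpha_i^2}{2vT}-\sum_t\frac{d_t^2\gamma_t^2}{2vN}+O(n^{3/4}\ell^5).
\end{align*}
In the last line, the definition of $\cD$ bounds the three cross terms $\sum_iA_i\sum_tf_{it}\gamma_t$, $\sum_tB_t\sum_if_{it}\alpha_i$ and $(\sum_iA_i)(\sum_tB_t)$.

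Tilting once more gives $\E_q[\exp(\lambda^\top X)\one_{\cM_\cT}]=\E_q[\exp(\lambda^\top X)]\,\bP_{q'}(\cM_\cT)$, with $q'_e=\tau+O(\delta)$. By Hoeffding's lemma the first factor is at most $\exp(C\|\lambda\|^2n^2\delta^2)$, and $n^2\delta^2=n\ell^2$. Lemma~\ref{lem:local} bounds the second factor. Moreover,
\[
\prod_{e\in\cT}F'_e(\theta_e)\le\exp(Cn\delta)\,\pi(\cT)\prod_{k\ne o}d_k .
\]
Drop the factors belonging to the root, which are at most one. Then $T$ times the integrand of \eqref{eq:density} is at most $\exp(n^{4/5}+C\|\lambda\|^2n\ell^2)\,\pi(\cT)\Phi(\cT,\Delta)$ multiplied by
\[
\prod_{i\le N}\frac{d_i}{\sqrt{2\pi vT}}\exp\Big(-\frac{d_i^2\alpha_i^2}{2vT}\Big)\prod_{t<T}\frac{d_t}{\sqrt{2\pi vN}}\exp\Big(-\frac{d_t^2\gamma_t^2}{2vN}\Big).
\]
This is a probability density, which proves Proposition~\ref{prop:dom}.
\end{proof}

\begin{proof}[\underline{Step 4: Expansion of the score}]
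We need two more lemmas. In the reference model, let $S_k$ be the set of vertices from which $k$ is reached by following parents, including $k$ itself. For trees this agrees with Step 2.

\begin{lemma}\label{lem:tree}
For every $\zeta>0$ there is $c>0$ such that, in the reference model and for large $n$,
\[
\bP\Big(\Big\|\sum_{k\ne o}\tx_{e(k)}\varphi(k,S_k)\Big\|>\zeta n\Big)\le e^{-cn}.
\]
\end{lemma}

\begin{lemma}\label{lem:lln}
Let $W(x)=\{|x|/2+(1/2-\tau)x\}/v$, and let $Q_{it}(\alpha,\gamma)$ be one of the three functions
\[
n(\alpha+\gamma)^2,\qquad nW(\alpha+\gamma)\Big(\frac{d_i\alpha}T+\frac{d_t\gamma}N\Big),\qquad \one\{\alpha+\gamma<0\}.
\]
Let $\bar Q_{it}$ be, respectively,
\[
nv\Big(\frac T{d_i^2}+\frac N{d_t^2}\Big),\qquad n\Big(\frac12-\tau\Big)\Big(\frac1{d_i}+\frac1{d_t}\Big),\qquad \frac12 .
\]
For every bounded nonrandom array $(c_{it})$, we have $\sum_{i,t}c_{it}\{Q_{it}(\alpha_i^\circ,\gamma_t^\circ)-\bar Q_{it}\}=o_P(n^2)$. Also $\max_e\bP(|\Delta_e^\circ|\le n^{-2/3})\to0$.
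\end{lemma}

With the certificate $a=a^\cT$ we have $nU(h)=n\xi+R_1-R_2$, where
\[
R_1=\sum_{e\in\cT}\tx_e(a_e-\psi_e),\qquad R_2=\sum_{e\notin\cT}\tx_e\big(s_e-\one\{\eps_e<0\}\big).
\]
We work on the event $\cG$.

\emph{The interpolated cells.} On the tree, $\eps_e=\theta_e$. Hence
\[
R_1=\sum_{k\ne o}\tx_{e(k)}\varphi(k,S_k)+\sum_{k\ne o}\tx_{e(k)}\big(\one\{\theta_{e(k)}<0\}-\tau\big).
\]
For fixed $\Delta$, the second sum has independent bounded terms in the reference model. Its mean there is $\bar R(\Delta)+O(1)$, where
\[
\bar R(\Delta)=\sum_{i,t}\tx_{it}f_{it}\Big(\frac1{d_i}+\frac1{d_t}\Big)\big(\one\{\theta_{it}<0\}-\tau\big).
\]
By Hoeffding's inequality and Lemma~\ref{lem:tree}, the trees with $\|R_1-\bar R(\Delta)\|>2\zeta n$ have total $\pi$-weight at most $e^{-cn}$, uniformly in $\Delta\in\cD$. Apply Proposition~\ref{prop:dom} with $\lambda=0$ and $\Phi$ the indicator of this event. It gives $R_1=\bar R(\Delta)+o_P(n)$.

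By \eqref{eq:close} and the last assertion of Lemma~\ref{lem:lln}, $\theta_e$ and $\Delta_e^\circ$ have the same sign in all but $o_P(n^2)$ cells. Lemma~\ref{lem:lln} then lets us replace the indicator in $\bar R$ by $1/2$, at a cost of $o_P(n)$. The resulting sum is zero by \eqref{eq:orth}. Thus $R_1=o_P(n)$.

\emph{The sign changes.} By Proposition~\ref{prop:tree}, the event that a given tree $\cT$ is selected depends only on $s^\cT$, up to a null set. So, given $(\cT,\Delta,s)$, the errors off the tree are independent, and $\eps_e$ has law $F_e$ conditioned on $\one\{\eps_e<\theta_e\}=s_e$.

The variable $s_e-\one\{\eps_e<0\}$ is then nonzero with conditional probability $O(\delta)$. Its conditional mean is $s_e(p_e-\tau)/p_e$ if $\theta_e>0$, and $(1-s_e)(p_e-\tau)/(1-p_e)$ otherwise. In both cases this equals $p_e-\tau+w_e(s_e-p_e)$. Each coordinate of $R_2$ has conditional variance $O(n^2\delta)=o(n^2)$. Therefore
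\begin{equation}\label{eq:R2}
R_2=\sum_e\tx_e(p_e-\tau)+\sum_e\tx_ew_e(q_e-p_e)+X+o_P(n),
\end{equation}
where including the tree cells in the first two sums has cost $O(n\delta)$.

For the first sum, use $p_e-\tau=f_e\Delta_e+f_e\tx_e^\top h/n+\frac12f_e'\Delta_e^2+O(\delta^3)$. The linear term in $\Delta$ disappears by \eqref{eq:orth}. By \eqref{eq:close}, replacing $\Delta$ by $\Delta^\circ$ in the quadratic term costs $O(n^2\delta\eta\ell)=o(n)$. Lemma~\ref{lem:lln} now shows that the first sum equals $nHh-nb+o_P(n)$.

For the second sum, use $w_e=f_eW(\Delta_e)+O(\delta^2)$ and $q_{it}-p_{it}=-(A_i+B_t)+O(\delta^2)$. The same replacement and Lemma~\ref{lem:lln} show that it equals
\[
-\Big(\frac12-\tau\Big)\sum_{i,t}\tx_{it}f_{it}\Big(\frac1{d_i}+\frac1{d_t}\Big)+o_P(n),
\]
which is $o_P(n)$ by \eqref{eq:orth}.

For $X$, apply Proposition~\ref{prop:dom} with $\Phi=1$ and $\lambda$ equal to $\pm\ell^{-3}$ times a coordinate vector. By Markov's inequality, for each coordinate $j$ and each $\zeta>0$,
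\[
\bP(\{|X_j|>\zeta n\}\cap\cG)\le2\exp\big(n^{4/5}+Cn\ell^{-4}-\zeta n\ell^{-3}\big)\to0 .
\]
So \eqref{eq:R2} gives $R_2=nHh-nb+o_P(n)$. This proves \eqref{eq:score}, and with it part (1).
\end{proof}

\subsection{Proof of Part (2)}

The vector $u=(\hat\alpha-\alpha^*,\,\gamma^*-\hat\gamma)$ minimizes $L_z$ for $z_e=\eps_e-x_e^\top(\hat\beta-\beta^*)$. By part (1), $\max_e|z_e-\eps_e|\le\ell/n$ with probability tending to one. Proposition~\ref{prop:point} holds for all such $z$ at once. It gives $\max_e|\Delta(u)_e-\Delta_e^\circ|\le C\eta\ell$, which is the claim.

\subsection{Proof of Part (3)}

By parts (1) and (2), $\max_e|\hat\eps_e-\eps_e|\le\delta$ with probability tending to one. Replacing $\hat\eps_e$ by $\eps_e$ thus changes $\hat f_e$ and $\hat f_e'$ by $O(\delta\nu^{-3})=o(1)$. After the replacement, the entries of each array are independent and bounded by $Cn^{1/4}$. Their means are $f_e+O(\nu)$ and, by integration by parts, $f_e'+O(\nu)$.

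An $N\times T$ matrix with independent centered entries bounded by $Cn^{1/4}$ has operator norm $O_P(n^{3/4})$ \cite[Theorem 4.4.5]{Ver}. By Hoeffding's inequality, its largest absolute row or column sum is $O_P(n^{3/4}\ell)$. So for every bounded nonrandom array $(c_e)$, the matrices
\begin{equation}\label{eq:kernel}
\big(c_e(\hat f_e-f_e)\big)\quad\text{and}\quad\big(c_e(\hat f_e'-f_e')\big)
\end{equation}
have operator norm $o_P(n)$, and row and column sums that are uniformly $o_P(n)$. In particular, $\max_k|\hat d_k/d_k-1|=o_P(1)$.

Let $\Lambda=(A_i+B_t)$ be additive with $\sum_tB_t=0$, so that $\|\Lambda\|_F^2=T\|A\|^2+N\|B\|^2$. Expanding the square and using \eqref{eq:kernel} gives $\sum_e(\hat f_e-f_e)\Lambda_e^2=o_P(1)\|\Lambda\|_F^2$, uniformly in $\Lambda$. Now fix a coordinate of the regressors and take $\Lambda=\tx-\hat x$, the $\hat f$-weighted additive fit of $\tx$. By its normal equations, \eqref{eq:orth} and \eqref{eq:kernel},
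\[
(c_0-o_P(1))\|\Lambda\|_F^2\le\sum_e\hat f_e\Lambda_e^2=\sum_e(\hat f_e-f_e)\tx_e\Lambda_e=o_P(n)\|\Lambda\|_F .
\]
Hence $\|\Lambda\|_F=o_P(n)$ and $\sum_e\hat f_e\Lambda_e^2=o_P(n^2)$. Together with \eqref{eq:kernel}, this gives $\hat G-G=o_P(1)$ and $\hat H-H=o_P(1)$.

In $\hat b$, write $\hat x=\tx-\Lambda$. The contribution of $\tx$ is $b+o_P(1)$, by the bounds on row and column sums. The contribution of $\Lambda$ is a constant times $n^{-1}$ times a sum of four bilinear forms in $(\hat f_e')$, a matrix of operator norm $O_P(n)$. In each form, the norms of the two vectors have product $o_P(1)$, because $\|A\|+\|B\|=o_P(\sqrt n)$ and the weights $T/\hat d_i^2$ and $N/\hat d_t^2$ are uniformly $O_P(1/n)$. Thus $\hat b-b=o_P(1)$, and part (3) follows from part (1). \qed

\section{Limit Law with One-Way Fixed Effects}\label{sec:one}

In this section, period effects are omitted from \eqref{eq:model} and \eqref{eq:est}. Redefine
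\[
\tx_{it}=x_{it}-\frac1{d_i}\sum_sf_{is}x_{is},\qquad b=-\frac v{2n}\sum_{i,t}\tx_{it}f_{it}'\frac T{d_i^2},
\]
and define $H,G,\Sigma,\xi$ from this $\tx$. Now $b=O(\sqrt{N/T})$ need not be bounded.

\begin{theorem}\label{thm:one}
Let Assumption~\ref{ass} hold in the one-way model. If $T\to\infty$ and $N(\log T)^8/T^2\to0$, then $\sqrt{NT}(\hat\beta-\beta^*)=H^{-1}(\xi+b)+o_P(1)$. In particular, $\Sigma^{-1/2}\{\sqrt{NT}(\hat\beta-\beta^*)-H^{-1}b\}$ converges in law to $\mathcal N(0,I_p)$.
\end{theorem}

\begin{proof}
Here $\ell=\log T$ and $\delta=\ell/\sqrt T$, and certificates need only have zero row sums. We center the convexity argument of Section~\ref{sec:proof} at $H^{-1}b$. It then suffices to prove \eqref{eq:score} at $h=H^{-1}b+h'$ for each fixed $h'$.

Fix a row and drop its index. Put $\omega_t=\tx_t^\top h/n$ and $z_t=\eps_t-\omega_t$. Then $|\omega_t|\le C(1/T+1/n)\le C/\sqrt T$ and $\sum_tf_t\omega_t=0$. Write $\tau T=k+\vartheta$ with $k$ an integer and $\vartheta\in[0,1)$. The order statistic $z_{(k+1)}$ has the certificate
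\[
a_t=\tau-(1-\vartheta)\one\{z_t\le z_{(k)}\}-\vartheta\one\{z_t\le z_{(k+1)}\}.
\]

\emph{The mean.} Fix $j\in\{k,k+1\}$, and let $Z_t$ be the $j$-th smallest of $(z_s)_{s\ne t}$. It is independent of $z_t$, and almost surely $z_t\le z_{(j)}$ if and only if $z_t<Z_t$. By Hoeffding's inequality, $\bP(|Z_t|>\delta)\le T^{-10}$. Let $\bar Z_t$ be $Z_t$ clipped to $[-\delta,\delta]$. Then
\begin{equation}\label{eq:rank}
\bP(z_t\le z_{(j)})=\tau+f_t(\E\bar Z_t+\omega_t)+\tfrac12f_t'\,\E(\bar Z_t+\omega_t)^2+O(\delta^3).
\end{equation}
For $|r|\le\delta$, the count $\#\{s\ne t:z_s\le r\}$ has mean $j+dr+O(\ell^2)$ and variance $vT(1+O(\delta))$. By the Berry--Esseen theorem, $\bP(Z_t\le r)$ is within $C\ell^2/\sqrt T$ of the distribution function of $\mathcal N(0,vT/d^2)$ at $r$. Integrating gives
\[
\E\bar Z_t=O(\ell^3/T),\qquad \E\bar Z_t^2=vT/d^2+O(\ell^4T^{-3/2}).
\]

The first of these bounds is too crude for the linear term of \eqref{eq:rank}. However, $\E\bar Z_t$ hardly depends on $t$. Indeed, for $t\neq t'$,
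\[
\bP(Z_t\le r)-\bP(Z_{t'}\le r)=\big\{\bP(z_{t'}\le r)-\bP(z_t\le r)\big\}\,\bP\big(\#\{s\ne t,t':z_s\le r\}=j-1\big).
\]
For $|r|\le\delta$ the first factor is $O(\delta)$, and the second is $O(T^{-1/2})$ by the Berry--Esseen theorem. So $\E\bar Z_t-\E\bar Z_{t'}=O(\ell^2T^{-3/2})$. Since $\sum_tf_t\tx_t=0$, it follows that $\sum_tf_t\tx_t\E\bar Z_t=O(\ell^2T^{-1/2})$. Inserting \eqref{eq:rank} into $\E a_t$ and summing over all cells, we get
\[
n\,\E U(h)=nb-nHh+O(N\ell^4T^{-1/2}+1).
\]
The error is $o(n)$ by the growth condition.

\emph{The variance.} For all but one $t$, we have $a_t-\psi_t=\one\{\eps_t<0\}-\one\{\eps_t<z_{(k+1)}+\omega_t\}$. With probability at least $1-T^{-5}$, we have $|z_{(k+1)}|\le\delta$ and
\[
\sum_t\tx_t\big(\one\{\eps_t<r+\omega_t\}-\one\{\eps_t<0\}\big)=\sum_t\tx_tf_t\omega_t+O(T^{1/4}\ell)\qquad\text{for all }|r|\le\delta.
\]
To see this, split each coordinate of $\tx$ into its positive and negative parts, apply Bernstein's inequality on a grid of spacing $1/T$, and use monotonicity in $r$. The main term on the right is nonrandom. So each coordinate of $\sum_t\tx_t(a_t-\psi_t)$ has variance $O(\sqrt T\ell^2)$. The rows are independent, and hence each coordinate of $U(h)-\xi$ has variance $O(\ell^2/\sqrt T)$. This proves \eqref{eq:score}.
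\end{proof}

\section{Summary}\label{sec:sum}

We found the limit distribution of the unsmoothed fixed effects quantile regression estimator, with two-way effects when $N\asymp T$ and with one-way effects for $N$ up to nearly $T^2$. In the two-way model we also obtained a uniform expansion of the effects and a feasible bias correction. The main device was the exact description of the greatest solution of a submodular problem.

The results cover balanced panels with independent errors and strictly exogenous regressors. Independence is used in an essential way in \eqref{eq:density}, and we make no claim about serially dependent errors or dynamic panels.

\appendix
\section*{Appendix A: Lemmas Used in the Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Lemma~\ref{lem:counts}]
Part (a) follows from Hoeffding's inequality. Each $\alpha_i^\circ$ or $\gamma_t^\circ$ is a sum of $O(n)$ independent centered terms of size $O(1/n)$, and each of the other quantities is a sum of $n^2$ such terms. Part (c) is a Chernoff bound.

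For (b), let $E$ be a set of cells and let $r_e\in[-\delta,\delta]$ be nonrandom. By Bernstein's inequality, with probability at least $1-2e^{-x}$,
\begin{equation}\label{eq:bern}
\Big|\sum_{e\in E}\big(\one\{\eps_e<r_e\}-\one\{\eps_e<0\}-f_er_e\big)\Big|\le C\big(\sqrt{|E|\delta x}+x+|E|\delta^2\big).
\end{equation}
Let $\Gamma=n^{-1}\mathbb Z\cap[-\delta/2,\delta/2]$. Take $E=I\times J$ with $|I|+|J|=m$, and $r_{it}=r_i+r_t$ with $r_i,r_t\in\Gamma$. There are at most $e^{3m\ell}$ such choices, and $|E|\le Cnm$. With $x=4m\ell$, a union bound shows that, with probability tending to one, the left side of \eqref{eq:bern} is at most $C\kappa m$ for all choices and all $m\geq1$. Now round $\alpha_i^\circ+\omega$ and $\gamma_t^\circ$ up and down to $\Gamma$. The indicators are monotone, and the linear term changes by at most $C|E|/n\le Cm$. This proves the bound for rectangles.

For a full row $i$, condition on the other rows. This fixes $\gamma_t^{(i)}=\gamma_t^\circ-\psi_{it}/d_t$, and by (a) we may assume $\max_t|\gamma_t^{(i)}|\le\delta/2$. Apply \eqref{eq:bern} with $x=4\ell$ to the thresholds $r+\gamma_t^{(i)}$, and take a union bound over $r\in\Gamma$ and $i$. The thresholds $\Delta_{it}^\circ+\omega$ lie between two such families whose values of $r$ differ by $O(1/n)$. Monotonicity gives the bound $C\kappa$. Columns are treated in the same way.
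\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
The characteristic function of a Bernoulli variable with mean $q$ has modulus at most $\exp\{-q(1-q)(1-\cos x)\}$ at $x$. By Fourier inversion, the probability is at most the average over $(\lambda,\mu)\in[-\pi,\pi]^{N+T}$ of
\[
\exp\{-(v-C\delta)(\mathcal E-\mathcal E_\cT)\},\qquad\text{where }\mathcal E=\sum_{i,t}\{1-\cos(\lambda_i+\mu_t)\}
\]
and $\mathcal E_\cT\le2(N+T)$ is the same sum over $\cT$. The region $\mathcal E>\delta n^2$ contributes at most $\exp(-c\delta n^2)$, which is negligible compared with the claimed bound.

On the remaining region, let $\phi$ be the argument of $\sum_i\exp(\sqrt{-1}\,\lambda_i)$. Let $m_1\in[0,1]$ be the average of $\cos(\lambda_i-\phi)$, and $m_2$ the average of $\cos(\mu_t+\phi)$. Then $\mathcal E=n^2(1-m_1m_2)$, so $m_1\ge1-\delta$. Since $1-m_1m_2=(1-m_1)+m_1(1-m_2)$, we get $\mathcal E\ge(1-\delta)\mathcal E_\phi$, where
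\[
\mathcal E_\phi=T\sum_i\{1-\cos(\lambda_i-\phi)\}+N\sum_t\{1-\cos(\mu_t+\phi)\}.
\]
The inequality $1-\cos(x+y)\le2(1-\cos x)+2(1-\cos y)$ and the degree bound give $\mathcal E_\cT\le C\delta\mathcal E_\phi$. Rounding $\phi$ to a grid of $NT$ equally spaced angles changes $\mathcal E_\phi$ by $O(1)$. So the integrand is at most $C\sum_\phi\exp\{-v(1-C\delta)\mathcal E_\phi\}$, with the sum taken over the grid. Each term factorizes over the coordinates. The lemma follows from Laplace's estimate
\[
\frac1{2\pi}\int_{-\pi}^\pi e^{-J(1-\cos x)}\,dx=\frac{1+O(1/J)}{\sqrt{2\pi J}}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
Fix an integer $K$, and put
\[
Y=\sum_{k\ne o}\tx_{e(k)}\varphi(k,S_k)\one\{|S_k|\le K\},\qquad Y'=\#\{k\in V:|S_k|>K\}.
\]
The sum in the lemma differs from $Y$ by at most $CY'$. The set $S_k$ does not depend on the choice made by $k$, and $\E\tx_{e(k)}=0$ by \eqref{eq:orth}. Hence $\E Y=0$.

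Suppose we delete the edge chosen by a vertex $j$ and then attach $j$ to a vertex $k_1$. The attachment affects $S_k$ only for the distinct vertices $k_1,k_2,\dots$ reached from $k_1$ by following parents. Before the attachment we already have $|S_{k_m}|\ge m$. So only the terms indexed by $j,k_1,\dots,k_K$ are affected, and changing one choice changes $Y$ and $Y'$ by at most $CK$. By McDiarmid's bounded differences inequality, for any $\zeta'>0$, each deviates from its mean by more than $\zeta'n$ with probability at most $C\exp(-c\zeta'^2n/K^2)$. It remains to prove that
\begin{equation}\label{eq:large}
\lim_{K\to\infty}\limsup_{n\to\infty}\E Y'/n=0.
\end{equation}

For $j\ne o$, let $\pi_{jl}\le C/n$ be the probability that $j$ picks $l$, and put $\mu_l=\sum_{j\ne o}\pi_{jl}\in[c,C]$. Let $\mathcal B_k$ be the branching process started from one individual of type $k$, in which an individual of type $l$ has independent Poisson$(\pi_{jl})$ numbers of children of each type $j\ne o$.

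Take a tree rooted at $k$ on a set $S$ of at most $K$ distinct types, and let $\Pi$ be the product of $\pi_{jl}$ over its child--parent pairs. The process $\mathcal B_k$ equals this tree with probability $\Pi\exp(-\sum_{l\in S}\mu_l)$. In the reference model, $S_k$ with the choices of $S_k\setminus\{k\}$ forms this tree with probability
\[
\Pi\prod_{j\notin S,\ j\ne o}\Big(1-\sum_{l\in S}\pi_{jl}\Big)\ge\Pi\exp\Big(-\sum_{l\in S}\mu_l\Big)\Big(1-\frac{CK^2}n\Big).
\]
The type of a new child takes any given value with probability at most $C/n$. So a type is repeated among the first $K$ individuals of $\mathcal B_k$ with probability at most $CK^2/n$. Summing over trees gives
\[
\bP(|S_k|>K)\le\bP(|\mathcal B_k|>K)+CK^2/n.
\]

Let $r_{m,l}$ be the probability that generation $m$ of $\mathcal B_l$ is nonempty, and let $r_m$ be its average over $l\in V$. Then $r_{m+1,l}=1-\exp(-\sum_{j\neq o}\pi_{jl}r_{m,j})$. Since $\sum_l\pi_{jl}=1$, Jensen's inequality gives $r_{m+1}\le1-\exp(-r_m)$. Thus $r_m\to0$ as $m\to\infty$, uniformly in $n$.

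The identity $\sum_l\pi_{jl}=1$ also shows that the expected size of each generation, averaged over the starting type, is at most one. By Markov's inequality, the average of $\bP(|\mathcal B_k|>K)$ over $k$ is at most $r_m+m/K$. Taking $m=\lceil\sqrt K\rceil$ proves \eqref{eq:large}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lln}]
First, $\bar Q_{it}$ is the mean of $Q_{it}(\alpha,\gamma)$ when $\alpha$ and $\gamma$ are independent centered normal variables with variances $vT/d_i^2$ and $vN/d_t^2$. For the second function, the term containing $|\alpha+\gamma|$ is odd and has mean zero, and the other term has the stated mean.

The $\psi_e$ are independent, identically distributed and bounded. Consider the four standardized sums of $\psi$ over two distinct rows and two distinct columns. Their joint law does not depend on which rows and columns are chosen. It converges to $\mathcal N(0,I_4)$ and has bounded moments of every order.

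Each $Q_{it}(\alpha_i^\circ,\gamma_t^\circ)$ is a function of two of these sums, with at most quadratic growth. The function depends on parameters $(d_i/n,\,d_t/n,\,N/T)$ in a compact subset of $(0,\infty)^3$. For each parameter value, it is jointly continuous in parameters and arguments at almost every argument. Passing to subsequences along which the parameters converge, we obtain
\[
\E\big[\{Q_{it}(\alpha_i^\circ,\gamma_t^\circ)-\bar Q_{it}\}\{Q_{i't'}(\alpha_{i'}^\circ,\gamma_{t'}^\circ)-\bar Q_{i't'}\}\big]\to0
\]
uniformly over $i\ne i'$ and $t\ne t'$. The other $O(n^3)$ pairs of cells contribute $O(1)$ each. So the sum in the lemma has second moment $o(n^4)$. The last assertion follows from the same normal limit, since $n^{-2/3}=o(n^{-1/2})$.
\end{proof}

\end{document}
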